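\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\db{\bar\partial}
\def\aC{\mathbb C}
\def\aD{\mathbb D}
\def\aT{\mathbb T}
\def\dist{\operatorname{dist}}
\def\re{\operatorname{Re}}

\begin{document}
\title{The corona theorem in the weak-star topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the corona theorem on every strongly pseudoconvex domain for the algebra $H^\infty$ with the weak-star topology, and with the topology of the projective limit of Poletsky--Stessin Hardy spaces. Namely, the ideal generated by corona data contains a bounded sequence converging pointwise to $1$. More generally, closed ideals satisfy a version of Wolff's theorem with Skoda's exponent.

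The weak-star corona theorem also holds on the bidisk. From the recent counterexample to the classical corona problem we deduce that it fails on polydisks of dimension at least $9$ and on some smooth convex domains.
\end{abstract}
\keywords{Corona problem, closed ideals, Hardy spaces}
\subjclass[2020]{Primary: 32A38; secondary: 32A35, 32W05, 46J15}
\maketitle

\section{Introduction}
In \cite{P} E. Poletsky identified the projective limit of the Hardy spaces $H^p_u(D)$ of \cite{PS} on a strongly pseudoconvex domain $D\subset\aC^n$. It is $H^\infty(D)$ with a locally convex topology, and he denoted it by $Y^p$. One of his aims was to reduce problems about $H^\infty$ to Hilbert spaces. The central such problem is the corona problem: if $f=(f_1,\dots,f_m)\in H^\infty(D)^m$ and $\inf_D|f|>0$, does the ideal $I(f)$ generated by the $f_j$ contain $1$?

On the unit disk $\aD$ it does, by the theorem of L. Carleson \cite{C}, and T. Wolff proved that $|h|\le|f|$ implies $h^3\in I(f)$ (see \cite[Ch. VIII]{G}). In several variables the equation $\sum f_jg_j=1$ was solved in larger spaces: in $H^p$, $p<\infty$, and in spaces of BMO type by N. Varopoulos \cite{V}, E. Amar \cite{A}, M. Andersson and H. Carlsson \cite{AC}, and \c S. Costea, E. Sawyer and B. Wick \cite{CSW}. For weakly pseudoconvex domains see the recent paper of X. Xing \cite{X}. In the preprint \cite{PWY} W. Pan, Z. Wang and J. Yu show that for $n\ge2$ bounded solutions need not exist, on any bounded domain with $C^2$ boundary and on the polydisk. Thus $I(f)$ need not be dense in norm.

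We show that on a strongly pseudoconvex domain $I(f)$ is nevertheless dense in $Y^p$ and in the weak-star topology. This is the case $h=\mathrm{const}$ of our main result, Theorem \ref{T:main}: if $|f|\le1$ and $|h|\le|f|^\kappa$ with $\kappa>\min\{m,n+1\}$, then for every small $\eps>0$ there are $g_j\in H^\infty(D)$ with
\[\Big|h(z)-\sum f_j(z)g_j(z)\Big|\le C\Big(\frac{\eps}{\eps+\dist(z,\partial D)}\Big)^{1/2},\]
where $C$ does not depend on $\eps$. Hence no proper closed ideal has all its zeros in the corona, and Wolff's theorem holds for closed ideals with the power $n+2$. The threshold for $\kappa$ is that of H. Skoda's division theorem \cite{S}, and it cannot be lowered when $m\le n$.

The proof uses the Koszul complex, as in L. H\"ormander's paper \cite{H1}. The new step is to cut off its unbounded term at depth $\eps$ in such a way that only a $\db$-problem concentrated at this one scale remains. That problem has a bounded solution. The tools are prepared in Sections \ref{S:reg} and \ref{S:db}. In Section \ref{S:par} we add parameters and obtain the result for the bidisk. In Section \ref{S:poly} we show that convexity of $D$ is not enough: for $n\ge9$, on $\aD^n$ and on some smooth convex domains, corona data may lie in a proper weak-star closed ideal. Only this last section relies on \cite{PWY}.

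\section{Ellipsoids and regularization of forms}\label{S:reg}
Throughout the paper $D=\{\rho<0\}$ is a bounded domain in $\aC^n$, where $\rho$ is a $C^2$ strictly plurisubharmonic function near $\overline D$ with $\nabla\rho\ne0$ on $\partial D$. After shrinking the domain of $\rho$ and multiplying $\rho$ by a constant, we may assume that $\{\rho\le3\}$ is compact and $\nabla\rho\ne0$ on $\{-1\le\rho\le3\}$. For $0\le t\le1$ we set $D_t=\{\rho<t\}$, and on $\{\rho<2t\}$ we define
\[r_t=2t-\rho,\qquad
\omega_t=i\partial\db(-\log r_t)=\frac{i\partial\db\rho}{r_t}+\frac{i\partial\rho\wedge\db\rho}{r_t^2}.\]
The domains $D_t$ are pseudoconvex, and $d=r_0$ is comparable on $D$ to the distance to $\partial D$. We denote by $|u|_t$ the pointwise norm of a form $u$ in the metric $\omega_t$. Constants $C$ never depend on $t$. Since $\omega_t\le(d/r_t)\omega_0$ on $D$, a $(0,q)$-form satisfies
\begin{equation}\label{e:comp}
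|u|_0\le(d/r_t)^{q/2}|u|_t\quad\text{on }D.
\end{equation}

For $a\in D_t$ let $E_t(a,c)$ be the ball with center $a$ and radius $c$ in the constant metric $\omega_t(a)$. If $c$ is small and $z$ lies in this ellipsoid, then $|z-a|^2\le Cc^2r_t(a)$, and Taylor's formula gives
\[|\rho(z)-\rho(a)|\le Ccr_t(a),\qquad|\partial\rho(z)-\partial\rho(a)|\le Ccr_t(a)^{1/2}.\]
So we can fix $c_0>0$, independent of $t$ and $a$, such that
\[0.9\,r_t(a)\le r_t\le1.1\,r_t(a),\qquad\omega_t(a)/2\le\omega_t\le2\omega_t(a)\quad\text{on }E_t(a,2c_0).\]
In particular, $E_t(a,2c_0)\subset D_t$ when $a\in D_{t/2}$. The volume of $E_t(a,c_0)$ is comparable to $r_t(a)^{n+1}$. Let $M_tu(a)$ be the square root of the mean value of $|u|_t^2$ over $E_t(a,c_0)$. Linear coordinates in which $\omega_t(a)$ is Euclidean will be called {\it normal at $a$}.

For each small $c>0$ the covering lemma for slowly varying metrics \cite[Section 1.4]{H2} provides points $a_i\in D_t$, finitely many if $t>0$, and smooth functions $\theta_i\ge0$ with the following properties:
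\begin{enumerate}
\item $\theta_i$ is supported in $E_t(a_i,2c)$, and $\sum\theta_i=1$ on $D_t$;
\item the first and second derivatives of $\theta_i$ in normal coordinates at $a_i$ are bounded by $C$;
\item each $E_t(a,c_0)$, $a\in D_t$, meets at most $N$ of the sets $E_i=E_t(a_i,3c)$.
\end{enumerate}
Here $C$ and $N$ depend only on $c$ and $n$.

The next lemma adapts de Rham's regularization to these metrics.

\begin{Lemma}\label{L:reg}
For $0\le t\le1$ there are linear operators $H$ and $R$, taking $L^2_{loc}$ forms of type $(0,q)$ on $D_t$ to forms of type $(0,q-1)$ and $(0,q)$ on $D_{t/2}$, such that
\[u=\db Hu+H\db u+Ru\]
whenever $u,\db u\in L^2_{loc}$. For $a\in D_{t/2}$,
\[|Ru|_t(a)\le CM_tu(a),\qquad|Hu|_t(a)\le C\sup_{E_t(a,c_0)}|u|_t.\]
If $t=0$, then also $\sup_DM_0Hu\le C\sup_DM_0u$.
\end{Lemma}
\begin{proof}
Let $B_i$ be the Bochner--Martinelli--Koppelman operator in normal coordinates at $a_i$. It vanishes on functions, it is a convolution with a kernel of size $|z|^{1-2n}$, and $\db B_i+B_i\db=1$ on currents with compact support. Take cut-off functions $\theta_i'$ supported in $E_i$, equal to $1$ on $E_t(a_i,2c)$, with $|\db\theta_i'|_t\le C$. Set
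\[H_1u=\sum\theta_i'B_i(\theta_iu),\qquad
R_1u=\sum\big(\theta_i'B_i(\db\theta_i\wedge u)-\db\theta_i'\wedge B_i(\theta_iu)\big).\]
Then $\db H_1+H_1\db=1-R_1$, so $R_1$ commutes with $\db$. Therefore
\[H=H_1(1+R_1+\dots+R_1^n),\qquad R=R_1^{n+1}\]
satisfy the required identity.

The values of $H_1u$ and $R_1u$ at a point depend only on $u$ on the sets $E_i$ containing this point. So for small $c$ the whole computation near $a\in D_{t/2}$ takes place in $E_t(a,c_0)$. By Young's inequality, $H_1$ and $R_1$ are locally bounded on every $L^p$ in normal coordinates, and $R_1$ is locally bounded from $L^p$ to $L^{p'}$ when $1/p-1/p'=1/(2n+2)$. Thus $n+1$ steps lead from $L^2$ to $L^\infty$, and the estimates follow.
\end{proof}

\section{Truncated solutions of the $\db$-equation}\label{S:db}
We will use H\"ormander's theorem in the following form (see \cite[VIII, Theorem 6.1]{D}, applied after multiplication by $dz_1\wedge\dots\wedge dz_n$). Integrals are taken with respect to the Lebesgue measure, and closed means $\db$-closed.

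\begin{Theorem}\label{T:H}
Let $\omega$ be a K\"ahler form on a pseudoconvex domain and let $\Phi$ be a smooth function with $i\partial\db\Phi\ge A\omega$, $A>0$. If a $(0,q)$-form $v\in L^2(e^{-\Phi})$ is orthogonal to all closed forms in this space, then
\[\int|v|_\omega^2e^{-\Phi}\le A^{-1}\int|\db v|_\omega^2e^{-\Phi}.\]
\end{Theorem}

We turn this into a uniform estimate by twisting the minimal solution, a device taken from \cite{BC}.

\begin{Lemma}\label{L:T}
There are $s\ge1$ and linear operators $T_t$, $0<t\le1$, such that for every bounded closed $(0,q)$-form $\alpha$ on $D_t$, $q\ge1$, we have $\db T_t\alpha=\alpha$ on $D_{t/2}$ and
\[\sup_{D_{t/2}}r_t^s|T_t\alpha|_t\le C\sup_{D_t}r_t^s|\alpha|_t.\]
\end{Lemma}
\begin{proof}
Mollifying $-\log r_t$, we get a smooth function $\varphi$ with $|\varphi+\log r_t|\le1$ on $D_t$ such that $\omega=i\partial\db\varphi$ lies between $\omega_t/2$ and $2\omega_t$ there.

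Take a covering from Section \ref{S:reg} with a fixed $c$. Join two indices when the corresponding sets $E_i$ meet, and let $l(i,j)$ be the distance in this graph. For $b=\log(2N)$ we have $\sum_ie^{-bl(i,j)}\le2$. The function $\psi_j=\sum_il(i,j)\theta_i$ differs from $l(i,j)$ by at most $1$ on $E_i\cap D_t$. Since $\sum\theta_i=1$, there is $C_1\ge1$, independent of $t$ and $j$, such that $|\db\psi_j|_\omega\le C_1$ and $i\partial\db\psi_j\le C_1\omega$ on $D_t$. Put $A=4b^2C_1^2$ and $2s=2A+n+1$.

Let $u$ be the solution of $\db u=\alpha$ of minimal norm in $L^2(D_t,e^{-2A\varphi})$. It depends linearly on $\alpha$. The form $ue^{-b\psi_j}$ is orthogonal to closed forms for the weight $\Phi=2A\varphi-b\psi_j$, and $i\partial\db\Phi\ge A\omega$. By Theorem \ref{T:H},
\[\int_{D_t}|u|_\omega^2e^{-2A\varphi-b\psi_j}\le\frac2A\int_{D_t}\big(|\alpha|_\omega^2+b^2C_1^2|u|_\omega^2\big)e^{-2A\varphi-b\psi_j}.\]
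The last term can be absorbed by the left side. If $|\alpha|_t\le r_t^{-s}$, we get
\[\int_{D_t}|u|_t^2\,r_t^{2A}e^{-b\psi_j}\le C\sum_ie^{-bl(i,j)}r_t(a_i)^{2A-2s+n+1}\le C.\]
Given $a\in D_{t/2}$, choose $j$ with $a\in E_j$. Then $\psi_j\le N$ on $E_t(a,c_0)$, so $M_tu(a)\le Cr_t(a)^{-s}$. By Lemma \ref{L:reg} the form $T_t\alpha=H\alpha+Ru=u-\db Hu$ has the required properties.
\end{proof}

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $k\ge0$ we set
\[t_k=2^{-k},\qquad\chi_k=\chi(d/t_k),\qquad w_k=\min\{d/t_k,t_k/d\}^{1/2}.\]
Since $|\db\rho|_0\le Cd$, we have $|\db\chi_k|_0\le Cw_k$. For a form on $D$ we write $\|\alpha\|=\sup_D|\alpha|_0$.

\begin{Proposition}\label{P:S}
There are linear operators $S$ and $S_k$, $k\ge0$, defined on closed $(0,q)$-forms $\alpha$ on $D$ with $q\ge1$ and $\|\alpha\|<\infty$, such that $\db S\alpha=\alpha$ and, with $C$ independent of $k$:
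\begin{enumerate}
\item if $q\ge2$, then $\|S\alpha\|\le C\|\alpha\|$;
\item if $q=1$, then $|S_k\alpha|\le C(k+1)\|\alpha\|$ and $|\db S_k\alpha-\chi_k\alpha|_0\le C\|\alpha\|w_k$;
\item if $q=1$ and $|\alpha|_0\le w_k$, then $|S\alpha|\le C\big(t_k/(t_k+d)\big)^{1/2}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We split $\alpha$ into closed pieces that extend beyond $\overline D$. Extend $\chi_k\alpha$ by zero and define on $D_{t_{k+1}}$
\[\beta_k=T_{t_k}(\db\chi_k\wedge\alpha),\qquad\alpha_k=\chi_k\alpha-\beta_k,\]
where $\beta_k=0$ if $q=n$. The forms $\alpha_k$ are closed. With $\alpha_{-1}=0$ let
\[u_k=T_{t_{k+1}}(\alpha_k-\alpha_{k-1})\quad\text{on }D_{t_{k+2}}\supset D.\]

Let $A_k$ be the supremum of $|\alpha|_0$ over $\{t_k\le d\le4t_k\}$ if $k\ge1$, and over $\{d\ge1\}$ if $k=0$. This set contains the supports of $\chi_k-\chi_{k-1}$, $\db\chi_k$ and $\db\chi_{k-1}$, where $\chi_{-1}=0$. On it $r_{t_k}$ is comparable to $t_k$, and $\omega_{t_k}$ to $\omega_0$. On $D_{t_{k+1}}$ the functions $r_t$ with $t=t_{k-1},t_k,t_{k+1}$ are comparable, and so are the metrics $\omega_t$. Hence two applications of Lemma \ref{L:T} give
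\begin{equation}\label{e:piece}
|\beta_k|_{t_k}+|u_k|_{t_k}\le CA_k\Big(\frac{t_k}{r_{t_k}}\Big)^s\le CA_k\frac{t_k}{t_k+d}\quad\text{on }D.
\end{equation}
Put $S_k\alpha=u_0+\dots+u_k$, so that $\db S_k\alpha=\chi_k\alpha-\beta_k$. By \eqref{e:piece} the forms $S_k\alpha$ converge locally uniformly on $D$ to a form $S\alpha$, and $\beta_k\to0$. Thus $\db S\alpha=\alpha$.

By \eqref{e:comp} and \eqref{e:piece}, $|\beta_k|_0\le C\|\alpha\|w_k$ and $|u_k|_0\le C\|\alpha\|$, which proves (2). If $q\ge2$, then $u_k$ has positive degree, so also $|u_k|_0\le C\|\alpha\|w_k$. Since $\sum w_k\le C$, we get (1).

In case (3) we have $A_j\le C2^{-|j-k|/2}$, so $|S\alpha|\le C$. Since $A_j\le C(t_k/t_j)^{1/2}$, we also have
\[|S\alpha|\le Ct_k^{1/2}\sum_j\frac{t_j^{1/2}}{t_j+d}\le C(t_k/d)^{1/2}.\qedhere\]
\end{proof}

\section{Closed ideals of bounded holomorphic functions}\label{S:ideals}
Let $f\in H^\infty(D)^m$ with $|f|\le1$, where $|\cdot|$ is the Euclidean norm, and write $f\cdot g=\sum f_jg_j$. We consider forms $\sum u_J\wedge e_J$ in the exterior algebra generated by $d\bar z_1,\dots,d\bar z_n$ and by the basis $e_1,\dots,e_m$ of $\aC^m$. The operator $\db$ and the operators constructed above act on the coefficients $u_J$. Let $\delta$ be the antiderivation with $\delta e_j=f_j$ that vanishes on scalar forms. Then $\delta^2=0$, $\delta\db=-\db\delta$, $|\delta u|_0\le|u|_0$, and $\delta g=f\cdot g$ for $g=\sum g_je_j$. We set $\ell=\min\{m,n+1\}$.

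\begin{Lemma}\label{L:K}
Let $v_p$, $1\le p\le\ell$, be $(0,p-1)$-forms on $D$ with values in $\Lambda^p\aC^m$, and let $v_{\ell+1}=0$. Suppose that
\begin{equation}\label{e:K}
\delta v_1=h,\qquad\db v_p=\delta v_{p+1},\qquad\sup_DM_0v_p\le C_0.
\end{equation}
Then there are $g^{(k)}\in H^\infty(D)^m$, $k\ge0$, with
\[|g^{(k)}|\le C(k+1),\qquad|h-f\cdot g^{(k)}|\le C\big(t_k/(t_k+d)\big)^{1/2},\]
where $C$ depends only on $D$, $m$ and $C_0$.
\end{Lemma}
\begin{proof}
By descending induction we construct closed forms $\alpha_p$, $2\le p\le\ell+1$, of the same type as $v_p$, with $\delta\alpha_p=\db v_{p-1}$ and $M_0\alpha_p\le C$. Let $\alpha_{\ell+1}=0$. Suppose that $\alpha_{p+1}$ has been constructed and $p\ge2$. By Lemma \ref{L:reg} the $(0,p)$-form $R\alpha_{p+1}=\alpha_{p+1}-\db H\alpha_{p+1}$ is closed and $\|R\alpha_{p+1}\|\le C$. Set
\[\alpha_p=v_p+\delta(H\alpha_{p+1}+SR\alpha_{p+1}).\]
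Then $\db\alpha_p=\db v_p-\delta\alpha_{p+1}=0$ and $\delta\alpha_p=\delta v_p=\db v_{p-1}$. The bound for $M_0\alpha_p$ follows from Lemma \ref{L:reg} and Proposition \ref{P:S}(1).

Now let $\alpha=R\alpha_2$ and $v=v_1+\delta H\alpha_2$. Then $\alpha$ is a closed $(0,1)$-form with $\|\alpha\|\le C$, and
\[\delta v=h,\qquad\db v=\delta\alpha.\]
Since $v=H\db v+Rv$, we have $|v|\le C$, and hence $|h|\le C$.

The usual solution $v+\delta S\alpha$ may be unbounded. We replace it by
\[G_k=\chi_kv+\delta S_k\alpha.\]
Here the data $f$ in $\delta$ are not truncated, so $\delta G_k=\chi_kh$ exactly. Moreover,
\[\db G_k=\db\chi_k\wedge v+\delta(\chi_k\alpha-\db S_k\alpha).\]
By Proposition \ref{P:S}(2), $|G_k|\le C(k+1)$ and $|\db G_k|_0\le Cw_k$. The mapping $g^{(k)}=G_k-S\db G_k$ is holomorphic and
\[h-f\cdot g^{(k)}=(1-\chi_k)h+\delta S\db G_k.\]
Both estimates now follow from Proposition \ref{P:S}(3).
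\end{proof}

\begin{Theorem}\label{T:main}
Let $D\subset\aC^n$ be a strongly pseudoconvex domain with $C^2$ boundary. Let $f\in H^\infty(D)^m$ and $h\in H^\infty(D)$ satisfy $|f|\le1$ and $|h|\le|f|^\kappa$, where $\kappa>\min\{m,n+1\}$. Then for every $0<\eps<1/2$ there is $g\in H^\infty(D)^m$ such that $|g|\le C\log(1/\eps)$ and
\[|h(z)-f(z)\cdot g(z)|\le C\Big(\frac\eps{\eps+\dist(z,\partial D)}\Big)^{1/2},\qquad z\in D.\]
The constant $C$ depends only on $D$, $m$ and $\kappa$.
\end{Theorem}
\begin{proof}
We may assume that $f\not\equiv0$. Outside $Z=\{f=0\}$ set
\[\tau=\sum\bar f_je_j,\qquad\sigma=\tau/|f|^2,\qquad v_p=h\sigma\wedge(\db\sigma)^{p-1}.\]
Since $\delta\sigma=1$ and $\delta\db\sigma=0$, we have $\delta v_1=h$ and $\db v_p=h(\db\sigma)^p=\delta v_{p+1}$ outside $Z$. The form $v_{\ell+1}$ vanishes because of its degree.

Fix $a\in D$ and $0\le q<\ell$, and use normal coordinates $\zeta$ at $a$. Since $\tau\wedge\tau=0$, we have $v_{q+1}=h|f|^{-2q-2}\tau\wedge(\db\tau)^q$. The coefficients of $(\db\tau)^q$ are multiples of the conjugated $q\times q$ minors of $df$. So, by the Cauchy--Binet formula, on $E_0(a,c_0)\setminus Z$
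\[|v_{q+1}|_0^2\,(dd^c|\zeta|^2)^n\le C|f|^{2\kappa-4q-2}(dd^c|f|^2)^q\wedge(dd^c|\zeta|^2)^{n-q}.\]
Let $\eta=\min\{1,(\kappa-\ell)/n\}$. Outside $Z$ we have
\[dd^c|f|^{2\eta}\ge\eta^2|f|^{2\eta-2}dd^c|f|^2,\]
and $2\kappa-4q-2\ge q(2\eta-2)$. Hence the right side of the previous estimate does not exceed
\[C(dd^c|f|^{2\eta})^q\wedge(dd^c|\zeta|^2)^{n-q}.\]
The function $|f|^{2\eta}$ is plurisubharmonic and bounded by $1$ on $E_0(a,2c_0)$. The Chern--Levine--Nirenberg inequality therefore gives $M_0v_{q+1}(a)\le C$.

A $\db$-equation between $L^2_{loc}$ forms extends across a proper analytic subset \cite[VIII, Lemma 7.3]{D}. Thus \eqref{e:K} holds on $D$, and we apply Lemma \ref{L:K} with $t_k\le\eps<2t_k$.
\end{proof}

For $m\le n$ no exponent $\kappa<m$ works. Indeed, suppose that $0\in D$ and take $f_j=z_j^N$ and $h=(z_1\cdots z_m)^{N-1}$. Then $|h|\le|f|^{m-m/N}$, while the monomial $h$ does not occur in the Taylor series of any element of $I(f)$. We do not know whether $\kappa=\ell$ is allowed in general.

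A sequence in $H^\infty$ {\it converges boundedly} if it is uniformly bounded and converges pointwise. The weak-star topology on $H^\infty$ of a bounded domain is the one inherited from $L^\infty$. Bounded convergence implies weak-star convergence. Conversely, by the Krein--\v Smulian theorem, a linear functional that respects bounded convergence is weak-star continuous (cf. \cite{RS}).

We recall the following from \cite{P}. Let $u$ be a negative continuous plurisubharmonic exhaustion function of Monge--Amp\`ere mass $1$. The norm of $H^p_u(D)$ is the limit, as $r\to0^-$, of the $L^p$ norms with respect to Demailly's measures on $\{u=r\}$. Point evaluations are continuous in this norm, and $H^2_u(D)$ is a Hilbert space. The balls of these norms, for all $u$, form a base of neighborhoods of $0$ in $Y^p$.

\begin{Corollary}\label{C:ideal}
Let $J$ be an ideal of $H^\infty(D)$ that is closed in the weak-star topology or in $Y^p$ for some $1\le p<\infty$. Let $f_1,\dots,f_m\in J$.
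\begin{enumerate}
\item If $h\in H^\infty(D)$ and $|h|\le C|f|$, then $h^{n+2}\in J$.
\item If $\inf_D|f|>0$, then $J=H^\infty(D)$.
\item If $J\ne H^\infty(D)$, then the elements of $J$ have a common zero in the closure of $D$ in the maximal ideal space of $H^\infty(D)$.
\end{enumerate}
\end{Corollary}
\begin{proof}
If $h_k\to h$ boundedly, then $h_k\to h$ weakly in $H^2_u(D)$. So convex combinations of the $h_k$ converge to $h$ in $H^2_u(D)$ and, being uniformly bounded, in $H^p_u(D)$. Thus in both cases $J$ is closed under bounded convergence. Now (1) follows from Theorem \ref{T:main} with $\kappa=n+2$, after multiplying $f$ and $h$ by constants. Part (2) is the case $h=1$, and (3) follows from (2) by compactness.
\end{proof}

Solvability of $f\cdot g=1$ in all classical Hardy spaces does not by itself give weak-star density. Let $\vartheta$ be a nonconstant singular inner function on $\aD$ whose measure is so smooth that $1/\vartheta$ has logarithmic growth. On the ball in $\aC^n$, $n\ge2$, the function $1/\vartheta(z_1)$ lies in $H^p$ for every $p<\infty$. But restriction to the $z_1$-axis shows that the ideal generated by $\vartheta(z_1)$ is not weak-star dense.

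\section{Corona data with parameters}\label{S:par}

\begin{Theorem}\label{T:par}
Let $X$ be a bounded domain and $f\in H^\infty(D\times X)^m$. Suppose that for some $M$ and every $a\in D$ there is $g^a\in H^\infty(X)^m$ with $|g^a|\le M$ and $f(a,\cdot)\cdot g^a=1$. Then a sequence in $I(f)$ converges boundedly to $1$.
\end{Theorem}
\begin{proof}
We may assume that $|f|\le1$. Take the covering of Section \ref{S:reg} with $t=0$. If $c$ is small, Cauchy's estimates give $|f\cdot g^{a_i}-1|\le1/2$ on $E_i\times X$. Let
\[\sigma(z,y)=\sum_i\theta_i(z)\frac{g^{a_i}(y)}{f(z,y)\cdot g^{a_i}(y)}.\]
Then $\delta\sigma=1$ and $|\sigma|+|\db_z\sigma|_0\le C$. So for each $y\in X$ the forms $v_p=\sigma\wedge(\db_z\sigma)^{p-1}$ satisfy \eqref{e:K} with $h=1$ and with $C_0$ independent of $y$.

These forms and $\delta$ are bounded and holomorphic in $y$. All other operators in the proof of Lemma \ref{L:K} are bounded, linear and independent of $y$. Hence the resulting mappings $g^{(k)}$ belong to $H^\infty(D\times X)^m$, and $f\cdot g^{(k)}\to1$ boundedly.
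\end{proof}

Carleson's theorem comes with a bound depending only on $m$, $\inf|f|$ and $\sup|f|$. So we obtain the following.

\begin{Corollary}
On $D\times\aD$, in particular on the bidisk, corona data generate a weak-star dense ideal.
\end{Corollary}

\section{Polydisks of high dimension}\label{S:poly}
We will need the following special case of \cite[Theorem 1.1]{PWY}.

\begin{Theorem}\label{T:PWY}
There is $F\in H^\infty(\aD^2)^2$ with $1/2<\inf|F|\le\sup|F|<1$ and $1\notin I(F)$.
\end{Theorem}

This gives a character that vanishes on $I(F)$, but such a character is not weak-star continuous. We will glue infinitely many approximations of $F$ so that the corresponding functionals converge in norm. Integrals over tori are taken with respect to the normalized Haar measure.

\begin{Lemma}\label{L:P}
For every $\eps>0$ there are a polynomial mapping $P:\aC^2\to\aC^2$ with $1/2\le|P|\le1$ on $\overline\aD^2$ and a trigonometric polynomial $\nu\ge0$ on $\aT^2$ with $\int\nu=1$ such that both components of $\int Pg\nu$ have modulus at most $\eps\sup_{\aT^2}|g|$ for every polynomial $g$.
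\end{Lemma}
\begin{proof}
Suitable Taylor polynomials $P$ of dilations of $F$ satisfy $1/2\le|P|\le1$ on $\overline\aD^2$ and converge to $F$. Suppose that for each of them there is a polynomial mapping $g$ with $|g|\le2/\eps$ and $\re P\cdot g>1$ on $\aT^2$. In the limit we get a bounded holomorphic $g$ with $\re F\cdot g\ge1$ on $\aD^2$. Then $F\cdot g$ is invertible, a contradiction.

So for some $P$ the convex set $\{\re P\cdot g:|g|\le2/\eps\}$ misses the open convex set of real continuous functions on $\aT^2$ greater than $1$. Separating them, we get a probability measure $\nu_0$ that satisfies the required inequality with $\eps/2$. Since $P$ is uniformly continuous on $\aT^2$, we can take for $\nu$ the convolution of $\nu_0$ with a Fej\'er kernel of high order.
\end{proof}

For $\phi\in L^1(\aT^5)$ the functional $h\mapsto\int h\phi$ is weak-star continuous on $H^\infty(\aD^5)$. We denote its norm by $\|\phi\|_*$; it can be computed on polynomials. If $\Theta_N$ are uniformly bounded functions whose Fourier series contain only monomials of degree at least $N$ in one fixed variable, then
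\begin{equation}\label{e:RL}
\|\phi\Theta_N\|_*\to0\quad\text{as }N\to\infty.
\end{equation}
Indeed, when $\phi$ is a trigonometric polynomial this norm is eventually $0$.

\begin{Theorem}\label{T:neg}
Let $n\ge9$ and let $\Omega$ be a domain with $\aD^n\subset\Omega\subset\aD\times(2\aD)^{n-1}$ such that $\overline\Omega\cap(\aT\times\aC^{n-1})\subset\overline\aD^n$. Then there is $\tilde f\in H^\infty(\Omega)^4$ with $\inf_\Omega|\tilde f|>0$ such that $I(\tilde f)$ is not weak-star dense.
\end{Theorem}
\begin{proof}
Denote the first five coordinates by $z=(z_0,\dots,z_4)$ and the next four by $y$. Let $K\subset\aC^5$ be the projection of $\overline\Omega$, and put $x_i=z_i/z_0$, $1\le i\le4$. Let $\gamma=1/25$ and $\eta_k=2^{-k}/100$. The proof has five steps.

{\bf Step 1:} {\it The construction.}

Let $\Delta_k=\{\zeta\in\aT:|1-\zeta|\le\eta_k/4\}$. Starting with $B_0=1$, let $O_k$, $k\ge1$, be the outer function with $O_k(0)=1$ whose modulus is $\eta_k/B_{k-1}$ off $\Delta_k$ and constant on $\Delta_k$. Put $B_k=B_{k-1}\|O_k\|_\infty$. The $O_k$ are Carleman's quenching functions. Take $P_k$ and $\nu_k$ from Lemma \ref{L:P} with $\eps_k=\eta_k/B_{k+1}$.

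Given integers $N_k$, we set $G_0=(0,0,0,1)$ and, for $k\ge1$,
\begin{align*}
x^{[k]}&=(x_1^{N_k},x_2^{N_k}),&G_k&=(P_k(x^{[k]}),0,0)&&\text{for odd }k,\\
x^{[k]}&=(x_3^{N_k},x_4^{N_k}),&G_k&=(0,0,P_k(x^{[k]}))&&\text{for even }k.
\end{align*}
Let $p_k=\prod_{j=1}^k\nu_j(x^{[j]})$, a product of Riesz type, with $p_0=1$. Starting with $b_0=Q_0=1$ and $\Gamma_0=\aT$, and given integers $N_k'$, we define
\begin{gather*}
b_k=z_0^{N_k'}\psi_k(z_0),\qquad Q_k=Q_{k-1}\cdot(1_{\Delta_k}O_k)(z_0^{N_k'}),\\
\Gamma_k=\{z_0\in\Gamma_{k-1}:z_0^{N_k'}\in\Delta_k\}.
\end{gather*}
Here $\psi_k$ is a Laurent polynomial such that on $\aT$ we have $0\le\psi_k\le1$,
\[\psi_k\ge1-\eta_k/4\ \text{ on }\Gamma_{k-1},\qquad\psi_k\le\eta_k\ \text{ where }|1-b_{k-1}|\ge\eta_{k-1}.\]
Then $|1-b_k|\le\eta_k/2$ on $\Gamma_k$, so the next function $\psi_{k+1}$ exists. The function $Q_k$ is supported on $\Gamma_k$ and $|Q_k|\le B_k$. Finally, let
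\[f^{(k)}=G_0+\sum_{j=1}^kb_j(G_j-G_{j-1}),\qquad
c_k=f^{(k)}-G_k=\sum_{j=1}^k(b_j-1)(G_j-G_{j-1}).\]
On $\Gamma_k\times\overline\aD^4$ we have $|c_k|\le\gamma/2$.

At stage $k$ we choose first $\psi_k$, then $N_k$, and then $N_k'$, the two integers being as large as the next three steps require.

{\bf Step 2:} {\it If the $N_k'$ are large, then the $f^{(k)}$ are polynomials with $1/3<|f^{(k)}|<3$ on $K$, and they converge locally uniformly on $K\cap\{|z_0|<1\}$ to a mapping $f$.}

Let $z\in K\cap\{|z_0|=1\}=\aT\times\overline\aD^4$. In the formula for $f^{(k)}$ replace $b_k$ by $\zeta\psi_k(z_0)$ with an arbitrary $|\zeta|\le1$. Let $l$ be the first index with $|1-b_l|\ge\eta_l$, and $l=k$ if there is none. Then $|1-b_j|\le\eta_j$ for $j<l$, and by induction $|b_j|\le\eta_j$ for $j>l$. So our vector differs from $(1-b_l)G_{l-1}+b_lG_l$ by at most $\sqrt2/100$. Since $G_{l-1}$ and $G_l$ are orthogonal, the length of the latter vector lies between $8^{-1/2}$ and $\sqrt5$. This gives the strict bounds $1/3$ and $3$.

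By compactness these bounds persist for all $|\zeta|\le1$ and $z\in K\cap\{|z_0|\ge r\}$, with some $r<1$ independent of $N_k'$. As $N_k'\to\infty$, the difference $f^{(k)}-f^{(k-1)}$ becomes a polynomial and tends to $0$ uniformly on compact subsets of $\{|z_0|<1\}$. The claim follows by induction.

{\bf Step 3:} {\it Suppose that each $N_k$ exceeds the degree of $p_{k-1}$ in every $x_i$. Then $\int_{\aT^4}p_k=1$. Moreover, if $j\ge1$ is $k$ or $k-1$, then the components $G_{j,i}$ of $G_j$ satisfy, for every polynomial $g(x)$,}
\begin{equation}\label{e:virt}
\Big|\int_{\aT^4}G_{j,i}\,g\,p_k\Big|\le\eps_j\sup_{\aT^4}|g|.
\end{equation}

The odd and the even factors of $p_k$ depend on different variables. Suppose that $j$ is odd; the other case is the same. The product of the odd factors is $q\,\nu_j(x^{[j]})$, where $q\ge0$ has degree less than $N_j$ and, by induction, mean $1$. Average $gq$ over the rotations of $x_1$ and $x_2$ by $N_j$-th roots of unity. All exponents in $gq$ exceed $-N_j$, so for fixed $(x_3,x_4)$ the result is a polynomial in $x^{[j]}$. The average of $q$ is identically $1$. Hence this polynomial is bounded by $\sup|g|$, and $q\,\nu_j(x^{[j]})$ has mean $1$. Lemma \ref{L:P} now gives \eqref{e:virt}.

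{\bf Step 4:} {\it For a multi-index $\mu$ let $\phi_k^\mu=c_k^\mu Q_kp_k$. If $N_k$ and $N_k'$ are large, then the $\phi_k^\mu$ converge in the norm $\|\cdot\|_*$ to weak-star continuous functionals $L_\mu$ with $\|L_\mu\|\le C\gamma^{|\mu|}$ and $L_0(1)\ne0$.}

We write $\phi_k^\mu-\phi_{k-1}^\mu$ as the sum of
\begin{align*}
U_1&=c_{k-1}^\mu Q_{k-1}p_{k-1}\big(\nu_k(x^{[k]})-1\big),&
U_2&=c_{k-1}^\mu Q_{k-1}p_k\,(O_k-1)(z_0^{N_k'}),\\
U_3&=-c_{k-1}^\mu Q_{k-1}p_k\,(1_{\aT\setminus\Delta_k}O_k)(z_0^{N_k'}),&
U_4&=(c_k^\mu-c_{k-1}^\mu)Q_kp_k.
\end{align*}
A nonconstant Laurent monomial in $x$ has total degree $0$ in $z$, so it has positive degree in one of the $z_i$. By \eqref{e:RL}, $\|U_1\|_*\to0$ as $N_k\to\infty$. Likewise $\|U_2\|_*\to0$ as $N_k'\to\infty$. Both norms are at most $2B_k(\gamma/2)^{|\mu|}$, which is less than $\eta_k\gamma^{|\mu|}$ for all but finitely many $\mu$. So we can choose $N_k$ and then $N_k'$ to make both at most $\eta_k\gamma^{|\mu|}$ for all $\mu$. The same bound holds for $U_3$ by the choice of $O_k$.

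We have $c_k-c_{k-1}=(b_k-1)(G_k-G_{k-1})$. Hence for fixed $z_0\in\Gamma_k$ the difference $c_k^\mu-c_{k-1}^\mu$ is a sum of $|\mu|$ terms. Each of them is a component of $G_k-G_{k-1}$ times a polynomial in $x$ bounded by $(\gamma/2)^{|\mu|}$. A polynomial in $z$ is, for fixed $z_0$, a polynomial in $x$, and the change of variables $z\mapsto(z_0,x)$ preserves the Haar measure. Integrating first in $x$ and using \eqref{e:virt}, we get for $k\ge2$
\[\|U_4\|_*\le|\mu|(\gamma/2)^{|\mu|}B_k(\eps_k+\eps_{k-1})\le3\eta_k\gamma^{|\mu|}.\]

Summing over $k\ge2$ and using $\|\phi_1^\mu\|_*\le B_1\gamma^{|\mu|}$, we obtain the convergence and the bound for $L_\mu$. A norm limit of weak-star continuous functionals is weak-star continuous. For $\mu=0$ we have $U_4=0$ and $\phi_0^0=1$, so $|L_0(1)-1|\le3\sum_{k\ge1}\eta_k<1$.

{\bf Step 5:} {\it The annihilating functional.}

Let $\mu'$ be obtained from $\mu$ by adding $1$ to the $i$-th entry. By \eqref{e:virt},
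\[\|f_i^{(k)}\phi_k^\mu-\phi_k^{\mu'}\|_*=\|G_{k,i}\phi_k^\mu\|_*\le B_k\eps_k\to0.\]
Since $f^{(k)}\to f$ boundedly on $\aD^5$ and $\phi_k^\mu\to L_\mu$ in norm, we get
\begin{equation}\label{e:shift}
L_\mu(f_ih)=L_{\mu'}(h),\qquad h\in H^\infty(\aD^5).
\end{equation}

Put $\tilde f=20f(z)-y$. It is bounded on $\Omega$, and $|\tilde f|\ge20/3-4>0$ there. Given $h\in H^\infty(\Omega)$, expand its restriction to $\aD^9\times\{0\}$ as $\sum h_\mu(z)y^\mu$ and set
\[\Lambda(h)=\sum_\mu20^{|\mu|}L_\mu(h_\mu).\]
Since $\|h_\mu\|_\infty\le\|h\|_\infty$ and $20\gamma<1$, this is a norm convergent series of weak-star continuous functionals. By \eqref{e:shift}, $\Lambda(y_ih)=\Lambda(20f_ih)$. Thus $\Lambda$ vanishes on $I(\tilde f)$, while $\Lambda(1)=L_0(1)\ne0$.
\end{proof}

The theorem applies to $\aD^n$. It also applies to the smooth convex domain
\[\Big\{|z_0|^2+\sum_{j=1}^{n-1}\lambda(|z_j|^2)<1\Big\},\]
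where $\lambda\ge0$ is a smooth convex function that vanishes exactly on $(-\infty,1]$ and has $\lambda(4)\ge1$. We do not know whether the weak-star corona theorem holds on $\aD^n$ for $3\le n\le8$.

\end{document}
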